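\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\quad}

\begin{document}
\title{A Surface Theorem for Poincar\'e Duality Groups of Dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the torus theorem for surfaces of any genus: a
$PD_3$--group that contains a closed surface group is word-hyperbolic, is a
Seifert manifold group, or acts on an $\R$--tree without a fixed point.
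Nothing is assumed about the position of the subgroup, and the group need not
be finitely presented. With the recent solution of Cannon's conjecture, this
gives an algebraic characterisation of the fundamental groups of closed
aspherical non-Haken 3--manifolds.
\end{abstract}

\section{Introduction}

Wall asked whether every Poincar\'e duality group of dimension 3
($PD_3$--group) is the fundamental group of a closed aspherical 3--manifold.
The group-theoretic form of JSJ theory gives a partial answer when the group is
orientable and contains $\Z^2$: it then splits or is a Seifert manifold group.
We treat surfaces of every genus.

\begin{theorem}\label{main}
Let $G$ be a $PD_3$--group containing the fundamental group of a closed
aspherical surface. Then $G$ is word-hyperbolic, or is the fundamental group of
a closed Seifert manifold, or acts isometrically on an $\R$--tree without a
fixed point.
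\end{theorem}

A group with no action of the last kind is said to have \emph{property FR}.

\begin{corollary}\label{cor}
A group is the fundamental group of a closed aspherical non-Haken 3--manifold
if and only if it is a $PD_3$--group, has property FR, and contains the
fundamental group of a closed aspherical surface.
\end{corollary}

Indeed, a hyperbolic $PD_3$--group has boundary $S^2$ \cite{BM,Be}. By Cannon's
conjecture, proved in the preprint \cite{OA}, it is therefore the group of a
closed hyperbolic 3--manifold. Conversely, a closed aspherical non-Haken
manifold is Seifert fibred or hyperbolic by geometrisation, so its group
contains a surface group \cite{KM}, and it has property FR by \cite{MS}.
Theorem \ref{main} itself uses neither \cite{OA} nor geometrisation.

A subgroup of type $FP_2$ and of infinite index in a $PD_3$--group is free or
contains a closed surface group \cite{KK}. So in a counterexample to Wall's
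conjecture with property FR, every such subgroup would be free.

The proof has two halves. In Section \ref{planes} we use the surface subgroup
to show that a group with property FR satisfies a polynomial homological
isoperimetric inequality. In Sections \ref{cuts} and \ref{crossing} we deduce
hyperbolicity. In each half, failure of the conclusion produces an invariant
measure on separating ``surfaces'', and we study how these cross.

We do not settle Wall's question. We say nothing about groups that do act on
$\R$--trees, which correspond to Haken manifolds, and we do not show that
surface subgroups exist.

\section{Reductions and Duality}

From now on $G$ is a $PD_3$--group with property FR which contains a closed
aspherical surface group $S$ and is not a Seifert manifold group. We must show
that $G$ is hyperbolic.

A non-orientable $PD_3$--group maps onto $\Z$, since its Euler characteristic
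and third Betti number vanish. So $G$ is orientable. By the torus theorem quoted
above \cite{DS,Bo,Wa}, it contains no $\Z^2$. We may thus take $S$ orientable of
genus at least 2. In particular $G$ is non-amenable.

\begin{lemma}\label{csa}
The centraliser $C$ of a non-trivial element is locally cyclic and malnormal.
Every virtually nilpotent subgroup of $G$ is abelian.
\end{lemma}
\begin{proof}
Castel \cite{Ca} shows that, in the absence of $\Z^2$, the group $C$ embeds in
$\mathbb Q$, and that $gc^pg^{-1}=c^q$ with $c\ne1$ forces $|p|=|q|$. Thus $C$
is the centraliser of each of its non-trivial elements. If
$C\cap gCg^{-1}\neq1$ then $g$ normalises $C$ and acts on it by $\pm1$. Then
$g^2\in C$, so $g\in C$. The last statement follows because a non-trivial
torsion-free virtually nilpotent group has a non-trivial abelian normal
subgroup.
\end{proof}

The letter $C$ will always denote such a centraliser.

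Chains and cochains have coefficients in $\F$ and are identified with their
supports. Since $G$ is of type $FP$, it acts freely and cocompactly on a
connected 2--complex $X$ with vertex set $G$ and $H_1(X)=0$. We choose a
particular $X$ in Section \ref{planes}. A \emph{filling} of a loop $\gamma$ is a
2--chain with boundary $\gamma$, and the \emph{area} of $\gamma$ is the least
size of a filling. We use duality in the following forms.

\begin{itemize}
\item[(D1)] Every 1--cocycle is $\delta U$ for some $U\subset G$. If $\delta U$
is finite then $U$ or $U^c$ is finite.
\item[(D2)] If $\alpha$ is a 1--cochain and $\delta\alpha$ is finite, then
$\delta\alpha=\delta\alpha'$ with $\alpha'$ finite. If $\delta\alpha$ has
bounded diameter, $\alpha'$ can be taken within bounded distance of it.
\item[(D3)] If $U$ is invariant under $g\neq1$ and $\delta U$ is finite modulo
$\langle g\rangle$, then $U$ or $U^c$ is finite modulo $\langle g\rangle$.
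\item[(D4)] A loop $\gamma$ has a dual 2--cocycle $\gamma^*$, with $O(|\gamma|)$
cells, within bounded distance of $\gamma$. Call a finite 1--cochain $\alpha$
with $\delta\alpha=\gamma^*$ a \emph{dual filling}. There is one of size
$O(\operatorname{area}\gamma)$. Conversely, a dual filling $\alpha$ gives a
filling of size $O(|\alpha|+|\gamma|)$ within bounded distance of
$\alpha\cup\gamma$.
\end{itemize}

The first two say that $H^1(G;\F G)=H^2(G;\F G)=0$. The third says that
$H^1(G;\F[G/\langle g\rangle])=H_2(\langle g\rangle;\F)=0$. For (D4), extend
$C_*(X)$ to a free resolution $C_*$ of finite type. It is equivariantly chain
homotopy equivalent to the complex $C_c^{3-*}$ of finite cochains. An
equivariant map of finitely generated free modules increases size by at most a
bounded factor and moves supports a bounded distance, and (D4) follows.

\begin{lemma}\label{connected}
$G$ is generated by the elements $g$ for which $S\cap gSg^{-1}$ is infinite.
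\end{lemma}
\begin{proof}
Since $G$ and $S$ are orientable, $S\backslash X$ has two ends \cite{KR}. They
give a non-trivial $S$--almost invariant set $U$. Suppose $S\cap gSg^{-1}=1$.
Then bounded neighbourhoods of $S$ and $gS$ have finite intersection. As $S$ is
one-ended, all but finitely many edges of $\delta U$ lie on one side of $gU$,
and vice versa. So one of the four intersections of $U$ or $U^c$ with $gU$ or
$gU^c$ has finite coboundary, and is finite by (D1).

If the lemma failed, the translates of $U$ would therefore form more than one
cross-connected component. These components are vertices of a minimal
$G$--tree, the regular neighbourhood of Scott and Swarup \cite{SS}. This
contradicts FR.
\end{proof}

\section{Walls and Trees}\label{walls}

Let $T$ be the symmetric generating set given by $X$, together with $1$. Let
$(x_n)$ be the random walk with uniform steps in $T$, $P$ its Markov operator,
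and $(\partial,\nu)$ its Poisson boundary. Put $\nu_x=x\nu$, so that
$\nu_y\le|T|\nu_x$ for adjacent $x,y$. For measurable $A\subset\partial$, the
martingale $\nu_{x_n}(A)$ tends to $1$ if the walk ends in $A$ and to $0$
otherwise.

Two subsets of $G$ \emph{cross} if each side of one meets each side of the
other. Otherwise they are \emph{nested}. We use the same words for subsets of
$\partial$, which are always taken modulo null sets.

\begin{definition}
Let $G$ act on a standard $\sigma$--finite measure space $(W,\lambda)$,
preserving $\lambda\neq0$.

A \emph{wall system} is an equivariant measurable family of proper non-empty
sets $U_w\subset G$, $w\in W$, such that
$d(x,y)=\lambda\{w: U_w\text{ separates }x,y\}$ is always finite. It is
\emph{bounded} if $d$ is bounded.

An \emph{ideal system} is an equivariant measurable family of sets
$A_w\subset\partial$ with $0<\nu(A_w)<1$, such that
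$K_t=\{w:t\le\nu(A_w)\le1-t\}$ has finite measure for each $t>0$.

A system of either kind is \emph{induced} if there is an equivariant measurable
map $W\to G/C$ for some centraliser $C$.
\end{definition}

We usually drop $w$ and call $U$ or $A$ a \emph{wall}. Put $t_0=1/(4|T|)$. An
ideal system gives the wall system $\hat A=\{x:\nu_x(A)>1/2\}$, because if
$\hat A$ separates $x$ from a neighbour then $A\in xK_{t_0}$. The walk
eventually stays in $\hat A$ or in its complement according as it ends in $A$
or not. From this and the definition of $\hat A$, the sets $\hat A,\hat B$ cross
exactly when $A,B$ cross.

\begin{lemma}\label{nested}
If almost all pairs of walls in a wall system are nested, the system is bounded.
\end{lemma}
\begin{proof}
Of the three ways to split four points into two pairs, at most one is realised
by a positive measure of walls. So $d$ is $0$--hyperbolic and spans an
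$\R$--tree on which $G$ acts. Now apply FR.
\end{proof}

\begin{lemma}\label{pieces}
In an ideal system a positive measure of pairs cross. If the system is induced,
a positive measure of pairs with different images in $G/C$ cross.
\end{lemma}
\begin{proof}
Let $B,B'\subset\partial$ have measures in $[t,1-t]$ and let $\eps<t$. There is
a $g\in G$ with
\begin{equation}\label{skew}
\nu_g(B')>1-\eps,\qquad \nu(gB)<\eps,
\end{equation}
and $g$ can be chosen outside any given coset of a subgroup of infinite index.
To see this take $g=x_{2n}$ with $n$ large. By martingale convergence the first
event is nearly determined by the first $n$ steps and the second by the last
$n$, while the probability of lying in the coset tends to $0$. By \eqref{skew}
the sets $B'\cap gB$, $B'-gB$ and $(B'\cup gB)^c$ are non-null. So if $gB$ and
$B'$ are nested then $gB\subsetneq B'$.

Suppose first that almost all pairs are nested. There are a set $\cB\subset K_t$
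of positive measure and a single $g$ such that \eqref{skew} holds for all
$B,B'\in\cB$. The families $g^j\cB$, $0<j<k$, are then disjoint and their walls
separate $1$ from $g^k$. This contradicts Lemma \ref{nested}.

Now suppose the system is induced and almost all crossing pairs have equal
images. Push $\lambda$ forward to the proper non-empty subsets of $G$ by both
$A\mapsto\hat A$ and $A\mapsto\hat A^c$. Divide the support of this measure into
the classes generated by crossing, and call a class that contains a crossing
pair a \emph{piece}. Crossing is an open condition. So pieces are open in the
support, and almost all walls over a given piece have the same image in $G/C$.
The stabiliser of a piece thus has infinite index. We keep one orbit of pieces.

Let $Q\ne Q'$ be pieces, $V\in Q$ and $V'\in Q'$. Exactly one side of $V$
contains a side of $V'$. It does not change when $V'$ is replaced by a member of
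$Q'$ crossing it, so we may say that $Q'$ lies on that side of $V$. Hence the
partitions of $G$ defined by $Q$ and by $Q'$ have one block each whose union is
$G$. A third piece is \emph{between} $Q$ and $Q'$ if one of its members has them
on opposite sides. As usual (see \cite{SS}), this makes the pieces a pretree.

Given $Q\ne Q'$, choose $V\in Q$ and $V'\in Q'$ coming from walls, with
$V'\subset V$. Apply \eqref{skew} to the corresponding subsets of $\partial$,
with $gQ\ne Q'$. We get $gV\subset V'$, so the pieces $Q,Q',gQ,gQ',g^2Q,\dots$
are aligned in this order. If all intervals of the pretree are finite, it embeds
equivariantly in a simplicial tree. The orbits there are unbounded,
contradicting FR.

So suppose that infinitely many pieces lie between $Q$ and $Q'$. For a piece $R$
let $d_R(x,y)$ be the measure of the members of $R$ separating $x,y$, and put
$d_n=\sum_R\min(1,nd_R)$. Of the partitions which the pieces induce on four
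given points, at most two have more than two blocks, and the others are nested.
So $d_n$ is Gromov hyperbolic with a constant independent of $n$. The stable
length of $g$ for $d_n$ tends to infinity, since each piece between $Q$ and $Q'$
eventually contributes $1$ to it.

The injective hull of $(G,d_n)$ is a geodesic $G$--space with the same
hyperbolicity constant \cite{La}. The least displacement of $T$ on it tends to
infinity. Rescaling by this displacement and passing to a limit as in \cite{Pau}
gives an action on an $\R$--tree without fixed point, again contradicting FR.
\end{proof}

\begin{proposition}\label{induced}
An induced wall system is bounded. No ideal system is induced.
\end{proposition}
\begin{proof}
Take an induced wall system. Since $C$ is amenable and $G$ is not, $P$ has norm
less than $1$ on $\ell^2(G/C)$, and hence on $L^2(W)$. So
$\sum_n\mathbb E\lambda(K\cap x_nK')<\infty$ whenever $K,K'$ have finite
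measure. For almost every $U$ the walk therefore visits each bounded
neighbourhood of $\delta U$ finitely often. The event that it eventually stays
in $U$ is a set $A\subset\partial$. We shall show that almost every $A$ is null
or conull. This gives the second statement.

It also gives the first. Let $u_x(w)=1_{U_w}(x)$. The function $\nu(A_w)-u_1(w)$
is the sum of the images of $\mathbb E(u_{x_1}-u_1)\in L^2(W)$ under the powers
of $P$, so it lies in $L^2(W)$. If $\nu(A_w)\in\{0,1\}$ almost everywhere then
$\nu(A_w)$ is invariant, and $d(1,x)=\|u_x-u_1\|^2$ is bounded.

Suppose, then, that $A$ is non-trivial with positive measure. Make $\delta U$ a
graph by joining edges that lie on a common 2--cell. Each component is a
cocycle, so the components form another induced wall system. If all of them gave
trivial subsets of $\partial$ then so would $U$, since the walk crosses only
finitely many. We may thus assume that every $\delta U$ is connected and every
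$A$ is non-trivial. Then $\delta U$ is infinite, and the sets $A$ form an ideal
system because $\nu(A_w)-u_1\in L^2(W)$.

We claim that $\delta U$ has one end. Multiply $W$ by a Bernoulli shift to make
the action free. The graphs $\delta U$ are then the components of a measure
preserving graph on a space of finite measure. Its equivalence relation comes
from an action of $C$, so it is amenable. Almost every component of such a graph
has at most two ends \cite{Ad,AL}.

If there are two ends, Poincar\'e recurrence gives sets of bounded diameter
which separate them and lie arbitrarily far out in both directions. Cut
$\delta U$ at two such sets and close up the two infinite parts using (D2). This
writes $\delta U$ as a finite cocycle plus two cocycles which lie near
$\delta U$ and far from $1$. With probability close to $1$ the walk never
crosses the last two, and the first bounds a finite set. So $A$ is trivial,
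which proves the claim.

Let $p(x)$ be the measure of the walls over the coset $C$ that pass within a
given distance of $x$. Then $p$ is a summable function on $C\backslash G$. For
$g\notin C$, the corresponding function $p'$ for the walls over $gC$ is summable
on $gCg^{-1}\backslash G$. By malnormality $\sum_xp(x)p'(x)<\infty$. So two
walls with different images almost always come near each other in only finitely
many places. Both have one end, so, as in the proof of Lemma \ref{connected},
one of the four intersections of their sides is finite. The corresponding
subsets of $\partial$ are nested, contradicting Lemma \ref{pieces}.
\end{proof}

\section{Fillings and Their Traces on Planes}\label{planes}

\begin{proposition}\label{poly}
The area of a loop is bounded by a polynomial in its length.
\end{proposition}

Realise $S$ by a hyperbolic surface with a one-vertex geodesic triangulation
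whose vertex lies on no closed geodesic. For each coset $xS$ take a triangulated
copy of $\mathbb H^2$ with vertex set $xS$. These are the \emph{planes}.

By Lemma \ref{connected} there are $g_1,\dots,g_k\notin S$ which together with
$S$ generate $G$, with each $H_i=S\cap g_iSg_i^{-1}$ infinite. Join each $x$ to
$xg_i$ by an edge, called a \emph{rung}, and attach finitely many orbits of
2--cells to obtain $X$. Choose $1\ne c_i\in H_i$, a generator if $H_i$ is
cyclic. The rungs of type $i$ at the points $xc_i^n$, $n\in\Z$, form a
\emph{ladder}. Each of its two sides lies at constant positive distance from a
geodesic in a plane. An edge is \emph{principal} if it lies in a plane or is a
rung for which $H_i$ is cyclic.

\begin{proof}[Proof of Proposition \ref{poly}]
Let $\gamma$ be a loop of length $L$. Choose a generic point, called a
\emph{vortex}, in each triangle of a plane that belongs to $\gamma^*$. There are
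$O(L)$ vortices, and an even number in each plane since $\gamma^*$ is the
coboundary of a finite cochain. In each plane join them in pairs by geodesic
segments, the \emph{strands}, of least total length.

On each plane a dual filling differs from the intersection cochain of the
strands by the coboundary of a finite set. So there is a dual filling $\beta$
which agrees with this intersection cochain on every plane. Put $M=|\beta|$. If
the proposition fails then by (D4) there is a sequence of loops with
$L\to\infty$ and $L^k=o(M)$ for every $k$.

Consider the measures $M^{-1}\sum_{g\in G}[g\beta]$ on the locally compact space
of non-zero 1--cochains, where brackets denote a point mass. They are invariant,
and the masses of the compact open sets of cochains containing an edge $e$ add
up to $1$ as $e$ runs through orbit representatives. A subsequence therefore
converges to a non-zero invariant measure $\lambda$. Since $|\delta\beta|=o(M)$,
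it is carried by cocycles. Writing each as $\delta U$ in both ways gives a wall
system $W$. An open condition of positive measure is satisfied by $g\beta$ for
at least $\eta M$ elements $g$, where $\eta>0$ depends only on that measure.

\begin{claim}\label{half}
Almost every $U$ meets each plane in no vertices, all vertices, or the vertices
of a half-plane (possibly with some of those on its boundary).
\end{claim}

If two strands came within distance $r$ at two places more than $2r$ apart, we
could shorten the pairing. So for all but $O(L^2)$ vertices $x$, the ball of
radius $r$ about $x$ in its plane contains no vortex and meets at most one
strand. The claim follows on letting $r$ grow.

\smallskip
For a plane $\Pi$ let $\Pi_R(U)$ be the set of its vertices within distance $R$
of $\delta U$, distance being measured in $X$.

\begin{claim}\label{two}
For almost every $U$, each $\Pi_R(U)$ has at most two limit points in the circle
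at infinity of $\Pi$.
\end{claim}

Otherwise there are a disc $\Delta\subset\Pi$ and three half-planes with two
properties. Every triangle with a vertex in each half-plane contains $\Delta$,
and for a positive measure of $U$ each half-plane contains infinitely many
points of $\Pi_R(U)$. Let $N$ be the set of vertices within $R$ of $\beta$, so
$|N|=O(M)$. For any $k$ there are eventually $\eta M$ translates of this
configuration in which each half-plane contains $k$ points of $N$, with $\eta$
independent of $k$.

Keep each point of $N$ independently with probability $1/k$, and take the convex
hull of the kept points in each plane. Each of the $\eta M$ translates of
$\Delta$ is covered with probability at least $1/8$, and they have bounded
overlap. But the hull of $n$ points of $\mathbb H^2$ has area at most $\pi n$,
so the expected total area is $O(M/k)$. For large $k$ this is a contradiction.

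\begin{claim}\label{unbounded}
Any wall system whose walls have the properties in Claims \ref{half} and
\ref{two} is unbounded.
\end{claim}

If it is bounded, the circumcentre of the functions $u_x=1_U(x)$ is an invariant
function $f$ on $W$ with $u_x-f\in L^2(W)$. The set
$D_w=\{x:|u_x(w)-f(w)|\ge1/2\}$ contains a side of $U_w$, and
$\{w:x\in D_w\}$ has finite measure. So for some half-plane $H$ in the plane
$\Pi$ of $S$, the set $Y=\{w:H\cap G\subset D_w\}$ has finite positive measure.

Take $s\in S$ with $sH\subset H$ and $\bigcup_ns^{-n}H=\Pi$. Then $sY\supset Y$,
so $sY=Y$ up to a null set. Hence $Y=\{w:S\subset D_w\}$, and $Y$ is
$S$--invariant. Some edge $e$ is cut by a positive measure of walls in $Y$. By
Poincar\'e recurrence almost every such wall cuts $s^ne$ for infinitely many
$n>0$, for every $s\in S$. This contradicts the property in Claim \ref{two}.

\begin{claim}\label{cosets}
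Fix $c\ne1$ and $k$. A union $F$ of at most $L^k$ cosets $x\langle c\rangle$
meets only $o(M)$ edges of $\beta$.
\end{claim}

Let $C$ be the centraliser of $c$. If $xC\neq yC$ and $s\in G$, then by
malnormality there is at most one $u\in xC$ with $us\in yC$. So for each $R$
only $O(L^{2k})$ pairs of points of $F$ lie within distance $R$ and in different
cosets of $C$.

If the claim fails, form a limit as above from the pairs $(g\beta,gF)$. The
second entry is non-empty on an invariant set of positive measure, and it lies
in a single coset of $C$. This gives an induced wall system satisfying Claims
\ref{half} and \ref{two}. Proposition \ref{induced} and Claim \ref{unbounded}
contradict each other.

\hd{Bonds}We next divide each wall into walls with connected sides. Add an ideal
vertex at each end of each side of each ladder, and regard it as belonging to
the plane of that side. Form a connected graph $\Gamma$ on all the vertices by
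joining any two in the same plane, and joining the two ideal vertices at each
end of a ladder. By Claim \ref{half}, membership of $U$ is eventually constant
along a side of a ladder in each direction, so $U$ extends to the ideal
vertices.

For each component $Z$ of $U$ in $\Gamma$, take each component $B$ of
$\Gamma-Z$. Call these the \emph{bonds} of $U$. Both sides of a bond are
connected, and every edge of $\Gamma$ cut by $U$ is cut by exactly one bond. On
each plane a bond is constant or gives the same partition as $U$.

An edge of a plane is cut by at most one bond, and only if $U$ cuts it. The ends
of a rung $e$ are joined by a path of length 3 in $\Gamma$, so at most three
bonds separate them. Moreover none does if $e$ is far from $\delta U$. For then,
in each of the two planes, at least one of the two ideal vertices of the ladder
lies on the same side of $U$ as $e$. If these occur at the same end of the
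ladder, we get a path of length 3 which $U$ does not cut. If not, $U$ cuts all
but finitely many rungs of the ladder, but not all of them. This has measure
zero: the events that the first uncut rung is the $n$th, for $n>0$, are
disjoint, have equal measure, and all imply that the $0$th rung is cut.

So the bonds and their complements form a wall system $W'$, with the product of
$\lambda$ and counting measure. It has the properties in Claims \ref{half} and
\ref{two}.

Let $B$ be a side of a bond. An edge of $X$ is \emph{inside} $B$ if both its
ends are in $B$ and, when it is a rung, so are the two ideal vertices at one end
of its ladder. The vertices of a half-plane span a connected graph, and $B$ is
connected in $\Gamma$. So any two points of $B\cap G$ are joined by edges inside
$B$.

\begin{claim}\label{inside}
For almost every $(U,B)\in W\times W'$, there is a side of $B$ inside which $U$
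cuts no edge.
\end{claim}

Grant this for the moment. Then $U$ is constant on that side of $B$, including
its ideal vertices. That side is connected in $\Gamma$, so every bond of $U$ is
constant on it. Thus almost all pairs in $W'$ are nested, and Lemma \ref{nested}
contradicts Claim \ref{unbounded}. It remains to prove Claim \ref{inside}.

\smallskip
Fix a large constant $R_1$. If a ladder stays at distance more than $R_1$ from
$\gamma$, we can compute $\beta$ on any of its rungs $e$ as follows.
\begin{itemize}
\item[$(*)$] Take a rung $e'$ far out in either direction, and join the ends of
$e$ to those of $e'$ by geodesics in the two planes. Then $\beta(e)$ is the
parity of the number of crossings of these geodesics with strands.
\end{itemize}
Indeed $\beta(e')=0$. Consecutive rungs, with short paths in the planes, bound
small chains that miss $\gamma^*$. And the resulting paths from $e$ to $e'$ can
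be straightened without passing a vortex.

Call $B\in W'$ \emph{bad} if it cuts an edge within $R_1$ of $\gamma$. The bad
walls have measure $O(L)$. If $B$ is not bad, all vortices lie well within one
side of it, and by convexity so do all strands. So $\beta$ vanishes on the plane
edges inside the other side. By $(*)$ it also vanishes on the rungs inside that
side, except on ladders passing within $R_1$ of $\gamma$.

Almost every $U$ cuts a principal edge. Otherwise it is constant on planes and
cuts a whole orbit of rungs under a conjugate of a non-cyclic $H_i$, against
Claim \ref{two}. So if Claim \ref{inside} fails there are edges $e_0,e_1$, a
principal edge $e$, and a set $\cB\subset W'$ of finite positive measure such
that:
\begin{itemize}
\item $e_0$ is inside $B$ and $e_1$ is inside $B^c$ for all $B\in\cB$;
\item $ge,ge_0,ge_1\in\beta$ for all $g$ in a set $J\subset G$ of size at least
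$\eta M$.
\end{itemize}
Discard from $J$ those $g$ for which one of these three edges is on a ladder
passing within $R_1$ of $\gamma$. Discard also those for which $ge$ is a rung
joining two planes that both contain vortices. As $e$ is principal, only
$O(L^2)$ ladders are involved, so by Claim \ref{cosets} we lose $o(M)$ elements.
Now \emph{every wall in $g\cB$ is bad, for every $g\in J$}.

Call a geodesic segment joining two vortices of one plane a \emph{chord}. There
are $O(L^2)$ chords. For $g\in J$, an end of $ge$ lies within a bounded distance
$R_2$ of a chord in its plane. This is clear for a plane edge. If $ge$ is a
rung, one of its planes has no strands. By $(*)$, the geodesics leaving its
other end in the two directions along the ladder both cross strands. That end is
therefore near the convex hull of four vortices, and so near a chord.

Halving $J$, we may assume that this end is always $gx_0$, for a fixed end $x_0$
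of $e$. Let $\Pi$ be the plane of $x_0$. The walls of $\cB$ separate $e_0$ from
$e_1$, so there is an $R$ with $x_0\in\Pi_R(B)$ for all $B\in\cB$.

\hd{Case A}There is a geodesic $m\subset\Pi$ whose ends are the limit points of
$\Pi_R(B)$ for a positive measure of $B\in\cB$. Shrink $\cB$ to these walls. If
$g\Pi=g'\Pi$ and $gm\neq g'm$ then $g\cB$ and $g'\cB$ are disjoint. The bad
walls have measure $O(L)$, and only $O(L)$ planes contain chords. So $gm$ takes
$O(L^2)$ values as $g$ runs through $J$. The stabiliser of $m$ is cyclic or
trivial, so this contradicts Claim \ref{cosets}.

\hd{Case B}There is no such geodesic. The pair of limit points, where there is a
pair, then has an atomless distribution on $\cB$. Distant points of $\Pi_R(B)$
are visually close to its limit points, uniformly for most $B$. So there is a
$K$ with the following property. For every segment $\ell$ passing within $R_2$
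of $x_0$ and at least half of the $B\in\cB$, there is a direction along $\ell$
in which no point of $\Pi_R(B)$ farther than $K$ from $x_0$ lies within $R_2$ of
$\ell$.

Apply this at $gx_0$, with $\ell$ the nearby chord. We obtain a set of pairs
$(g,B)$, with $g\in J$ and $B\in g\cB$, whose measure is at least a constant
times $M$. For each pair, $gx_0$ is within bounded distance of the first or last
point of $(g\Pi)_R(B)$ near that chord. A given wall and a given chord thus
account for only $O(1)$ elements $g$. All these walls are bad, so the pairs have
measure $O(L\cdot L^2)=o(M)$, a contradiction.
\end{proof}

\section{Minimal Cuts}\label{cuts}

Given three sets $A,B,B'$, call
$$A\cap B\cap B',\quad A-(B\cup B'),\quad B-(A\cup B'),\quad B'-(A\cup B)$$
their \emph{four cells}.

\begin{proposition}\label{system}
If $G$ is not hyperbolic, there is an ideal system with the following
properties. In {\rm(a)} and {\rm(b)} any wall may be replaced by its complement.
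\begin{itemize}
\item[\rm(a)] One of the four cells of any three walls is null.
\item[\rm(b)] If each of $A\cap A'$ and $(A\cup A')^c$ meets each of $B\cap B'$
and $(B\cup B')^c$, then $A\triangle A'$ and $B\triangle B'$ are disjoint.
\item[\rm(c)] For $t,\eta>0$, the set $\{g:\lambda(K_t\cap gK_t)>\eta\}$ is
covered by finitely many cosets of abelian subgroups.
\end{itemize}
\end{proposition}

The proof occupies this section. Write $G_r$ for the ball of radius $r$ about
$1$.

\hd{A cut of polynomial size}Since $G$ is not hyperbolic, for arbitrarily large
$n$ there is a loop $\gamma$ of length $O(n)$ which contains a geodesic segment
of length $2n$ and otherwise stays at distance at least $n$ from its midpoint
$p$. (Truncate a thick triangle, as in the proof of \cite[III.H.2.9]{BH}.) Let
$q$ be an end of the segment, and map $X$ to $\R^2$ by the distances to $p$ and
$q$. The image of $\gamma$ stays $n/4$ away from $(n/2,n)$ and winds round it an
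odd number of times. So every filling has a cell at distance at least $n/4-O(1)$
from $\gamma$.

Let $\alpha$ be a dual filling of least size. By (D4) and Proposition
\ref{poly}, its size is polynomial in $n$, and it has an edge at distance at
least $n/5$ from $\gamma$. Translate this edge to $1$. A loop in $G_r$ is a sum
of loops in $G_r$ of length at most $2r+1$, and by Proposition \ref{poly} these
have fillings in a ball whose radius is polynomial in $r$. So if $L$ is the
integer part of a suitable small power of $n$, then $\alpha$ agrees on $G_{L^8}$
with a coboundary $\delta U$, and $|\alpha|\le L^d$ with $d$ fixed. All
estimates below are for large $L$ in this sequence.

Put $b(r)=|U\cap G_r|$. Adding $\delta(U\cap G_r)$ to $\alpha$ does not reduce
its size, so $|\delta(U\cap G_r)|=O(b(r+1)-b(r))$ for $r\le L$. Non-amenability
then makes $b(L)$ exponentially large in $L$. The same holds for $U^c$.

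For $Z\subset G$ put
$$h_Z=\frac1L\sum_{n=L}^{2L-1}P^n1_Z .$$
Then $h_Z(x)=\mu(x^{-1}Z)$, where $\mu$ is a probability measure on $G_{2L}$
whose atoms are exponentially small in $L$. We have $|h_Z-Ph_Z|\le1/L$.
Following the walk one step at a time gives
\begin{equation}\label{poincare}
\sum_{x\in G_r}|h_Z(x)-1_Z(x)|=O\bigl(L\,|\delta Z\cap G_{r+2L}|\bigr).
\end{equation}
Say $Z$ is \emph{balanced at} $x$ if $t_0\le h_Z(x)\le1-t_0$. If $h_Z$ passes
the value $1/2$ along an edge, then $Z$ is balanced at an end of that edge,
because $|h_Z-Ph_Z|\le1/L$. So by \eqref{poincare}, applied to $U$ and $U^c$,
the set $U$ is balanced at a point of $G_L$.

\hd{Minimising}Let $m(\rho)$ be the least value of $|\delta Z\cap G_\rho|$ over
sets $Z$ balanced at $1$. For $L^7\le\rho\le L^8/2$ it is increasing and lies
between $1$ and $L^d$. So there is a $\rho$ in this range with
$$m(\rho+L^6)\le1.01\,m,\qquad\text{where } m=m(\rho-L^6).$$
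From now on $U$ is a set realising $m(\rho+L^6)$. Put $h=h_U$, $V_x=x^{-1}U$ and
$\kappa(Z)=|\delta Z\cap G_\rho|$. Then $\kappa(V_x)\le1.01m$ for
$x\in G_{L^6}$.

Call $Z$ \emph{big} if $h_Z>1/2$ somewhere on $G_{L^6}$. If $Z$ and $Z^c$ are
both big then $Z$ is balanced at a point of $G_{L^6}$, so $\kappa(Z)\ge m$. If
$Z$ is not big and $\kappa(Z)\le4m$, then $|Z\cap G_{L^6}|\le L^{d+2}$ by
\eqref{poincare}.

\begin{lemma}\label{three}
If three sets each have $\kappa\le1.1m$, one of their four cells is not big.
\end{lemma}
\begin{proof}
An edge joining two of the cells is cut by two of the three sets, and any other
edge leaving a cell is cut by at least one. So the values of $\kappa$ on the
cells add up to at most $3.3m$. Four disjoint big sets would give at least $4m$.
\end{proof}

Give $x\in G$ the weight $\omega(x)=e^{-|x|/L^3}$, and put
$$N(t)=\{x\in G_{L^4}:t\le h(x)\le1-t\},\qquad v(t)=\omega(N(t)).$$
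Then $v(t_0)\ge1$, and $|N(t)|\le L^{d+2}$ for fixed $t$ by \eqref{poincare}.
Right translation by an element of $G_{L^3}$ changes weights by a factor of at
most $e$. The part of a set of polynomial size lying outside $G_{L^4/2}$ has
exponentially small weight, and we omit errors of this size.

\begin{lemma}\label{levels}
For fixed $t$ we have $v(t)=O(v(t_0))$.
\end{lemma}
\begin{proof}
We may take $t<t_0$. Let $\psi=(\min(h,1-h)-t)_+$ on $G_{L^4}$ and $\psi=0$
elsewhere. Let $\phi=\psi$ where $h<1/2$ and $\phi=-\psi$ elsewhere. Sum
$\omega\phi\,(h-Ph)$ by parts. On an edge of $G_{L^4}$ where $h$ does not pass
$1/2$ we have $\nabla\phi\,\nabla h\ge|\nabla\psi|^2$, and the other edges meet
$N(t_0)$. Hence
$$\textstyle\sum\omega|\nabla\psi|^2=O\bigl(v(t_0)+v(t)/L\bigr).$$
Non-amenability, applied to $\sqrt\omega\,\psi$, bounds $\sum\omega\psi^2$ by a
constant times the left side. Thus $t^2v(2t)=O(v(t_0)+v(t)/L)$. Apply this $d+2$
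times, halving $t$ each time, and finish with $v\le L^{d+2}$.
\end{proof}

\hd{Boxes}We need two standard facts about a family of sets of bounded
VC--dimension in a probability space \cite{Mat}.
\begin{itemize}
\item There is a set of points, of size bounded in terms of $\eps$, such that
two members with the same trace on it differ by measure at most $\eps$.
\item The family can be divided into $\eps^{-O(1)}$ classes, in each of which
any two members differ by measure at most $\eps$.
\end{itemize}

Fix $t$. Put $N=N(t/2)$, $N^0=N\cap G_{L^4/2}$ and $N^+=NN^{-1}N$. For
$I\subset G$, say that $y$ is \emph{$(I,r)$--generic} if it lies in no set $Z$
with $|Z\cap G_r|\le L^{d+2}$ that is an intersection of sides of three sets
$V_x$, $x\in I$. When $I\subset G_{L^6}$ and $r\le L^6$, Lemma \ref{three} shows
that one of the four cells of any three such sides contains no generic point.

Since $N^+$ has polynomial size, the $(N^+,L^5)$--generic points have
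$\mu$--measure $1-o(1)$. On these points the sets $V_x$, $x\in N^+$, have
VC--dimension at most 3. Apply the first fact to these sets together with
$\emptyset$ and $G$. We get a set $Y$ of boundedly many generic points such that
the trace of $V_x$ on $Y$ determines $h(x)$ to within $t/2$, and is neither
$\emptyset$ nor $Y$ for $x\in N(t)$.

Group the points $x\in N^+\cap G_{L^4}$ by this trace, and let $E_1,\dots,E_l$
be the groups that meet $N(t)$. Their number is bounded, they cover $N(t)$, and
they lie in $N$. A \emph{box} is an intersection of right translates $E_ig$, at
least one of which has $g=1$.

\begin{lemma}\label{boxes}
The traces of boxes on $N^0$ have bounded VC--dimension. Any intersection of
boxes agrees on $N^0$ with the intersection of at most four of them.
\end{lemma}
\begin{proof}
If $E_ig$ meets $N$ then $g\in N^{-1}N$. So for $x\in N^0$ we have
$xg^{-1}\in N^+$. We only use translates with $|g|\le L^3$, and include this
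restriction in the definition of a box. Then $xg^{-1}\in G_{L^4}$ too. As
$V_{xg^{-1}}=gV_x$, the condition $x\in E_ig$ prescribes the trace of $V_x$ on
$g^{-1}Y$. The points of $g^{-1}Y$ are $(N,L^6)$--generic.

The trace of a box on $N^0$ is therefore empty or has the form
$\{x:Y_1\subset V_x,\ Y_0\cap V_x=\emptyset\}$, where $Y_0,Y_1$ are non-empty
sets of $(N,L^6)$--generic points. Shrink $Y_0$ and $Y_1$ as far as possible,
keeping them non-empty, without changing this set. If $Y_0$ still had three
points, then for each of them some $V_x$ would contain it and $Y_1$, but not the
other two. All four cells of these three sets would contain generic points. So
$|Y_0|\le2$, and likewise $|Y_1|\le2$. This proves the second statement. It also
proves the first, since the sets $\{x:y\in V_x\}$ with $y$ generic shatter no
three points.
\end{proof}

\begin{lemma}\label{commute}
There is an $\eps_0>0$ with the following property for large $L$. Let $E$ be a
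box defined by translations in $G_L$, with $\omega(E)\ge1/L$. If $a,b\in G_L$
and both $\omega(E\triangle Ea)$ and $\omega(E\triangle Eb)$ are at most
$\eps_0\,\omega(E)$, then $a$ and $b$ commute.
\end{lemma}
\begin{proof}
For non-commuting $a,b$ let $D_k$ be the set of words of length at most $k$ in
them. The group they generate is not virtually nilpotent. By the finitary Gromov
theorem \cite{ST}, for every $K$ we have $|D_k|>k^K$ once $k$ exceeds a bound
depending only on $K$.

Moreover, for large $k$ the set $D_k$ is not covered by $k^K$ cosets $Cg$ of a
centraliser. Otherwise $D_{\lfloor k/3\rfloor}$ would have more than $k^K$
elements in one coset, so $C\cap D_{k-1}$ would have more than $k^K$ elements
$x$. One of $a,b$, say $a$, is outside $C$. By malnormality the elements
$ax\in D_k$ lie in different cosets, a contradiction.

Suppose now that non-commuting $a,b$ satisfy the hypothesis with some
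$\eps\le\eps_0$ in place of $\eps_0$. Put $k=\lfloor\eps^{-1/2}\rfloor$ and
$E'=\bigcap_{g\in D_k}Eg^{-1}$. Each $E\cap Eg^{-1}$ misses a proportion
$O(k\eps)$ of $E$. By Lemma \ref{boxes} so does $E'$, and hence
$\omega(E')\ge\omega(E)/2$.

The boxes $E'g$, $g\in D_k$, lie in $E$. By the second fact we can divide $D_k$
into $k^{O(1)}$ classes so that
$\omega(E'\triangle E'g'g^{-1})\le\eps^2\omega(E')$ whenever $g,g'$ are in the
same class. If all these elements $g'g^{-1}$ commuted, $D_k$ would be covered by
$k^{O(1)}$ cosets of a centraliser. So, if $\eps_0$ is small, two of them do not
commute. We have replaced $(E,\eps)$ by $(E',\eps^2)$.

Start with $\eps=\eps_0$ and repeat until, for the first time, $k\ge L^{1/4}$.
This takes $O(\log\log L)$ steps and ends with $k=O(L^{1/2})$. Each step
multiplies word lengths by at most $2k$. So all translations used lie in
$G_{L^3}$, and all the boxes $E$ have weight at least $L^{-2}$. At the last step
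$Eg$ meets $E$ for every $g\in D_k$. Thus $|D_k|\le|N|^2\le k^{8d+16}$, which
contradicts the first paragraph.
\end{proof}

\begin{proof}[Proof of Proposition \ref{system}]
Place mass $\omega(x)/v(t_0)$ at the function $h_{V_x}=h(x\,\cdot)$ for each
$x\in G_{L^4}$. By Lemma \ref{levels} a subsequence of these measures converges,
on the locally compact space of functions $f\colon G\to[0,1]$ with $0<f(1)<1$,
to a non-zero Radon measure $\lambda$. It is invariant and is carried by harmonic
functions. Put $K_t=\{f:t\le f(1)\le1-t\}$.

We first prove (c), for $K_{2t}$. Take any finite set of $g$ with
$\lambda(K_{2t}\cap gK_{2t})>\eta$. For large $L$, each such $g$ has a box
$F_g=E_i\cap E_jg$ whose weight is at least a fixed proportion of $\omega(N)$.
The set $F_gg^{-1}$ is also a box. By the second fact we can divide these $g$
into boundedly many classes such that, for $g,g'$ in one class, $F_g$ is as close
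as we please to $F_{g'}$, and $F_gg^{-1}$ to $F_{g'}g'^{-1}$. Then $g^{-1}g'$
nearly preserves $F_g$. By Lemma \ref{commute} each class lies in a coset of an
abelian subgroup. The number of classes does not depend on the finite set
chosen, so (c) follows by compactness.

The probability that $x_n$ lies in a given coset of an abelian subgroup tends to
$0$. So (c) gives $\mathbb E\lambda(K_t\cap x_nK_t)\to0$. For almost every $f$
the martingale $f(x_n)$ therefore tends to $0$ or $1$, that is,
$f(x)=\nu_x(A)$ for some $A\subset\partial$. The functions of this form in the
support of $\lambda$ are our ideal system.

Suppose an intersection of sides of a few walls is non-null. Choose $y\in G$ at
which it has $\nu_y$--measure greater than $0.99$, and approximate the walls at
$y$ by sets $V_x$. The corresponding intersection of sides of the $V_x$ is big.
So (a) follows from Lemma \ref{three}.

For (b), suppose by symmetry that $A-A'$ meets $B-B'$, and use the same letters
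for approximating sets. Both $A\cup B$ and its complement are big, so
$$\kappa(A\cap B)\le\kappa(A)+\kappa(B)-\kappa(A\cup B)\le1.02m .$$
The four cells of $A\cap B$, $A'$, $B'$ are all big. This contradicts Lemma
\ref{three}.
\end{proof}

\section{Crossing Walls}\label{crossing}

The following proposition completes the proof of Theorem \ref{main}.

\begin{proposition}
No ideal system has the properties {\rm(a), (b), (c)} of Proposition
\ref{system}.
\end{proposition}
\begin{proof}
Suppose there is one. We shall build a set contradicting (D3).

\begin{claim}\label{mixing}
For each $t$ we have $\lambda(K_t\cap gK_t)\to0$ as $g\to\infty$.
\end{claim}

Any translate of $K_t$ lies in some $K_{t'}$. So if the claim fails, (c) gives a
centraliser $C$, a $t$, and distinct $c_n\in C$ such that the functions
$1_{c_nK_t}$ have a non-zero weak limit. Let $Y$ be the essential union of the
supports of all such limits for this $C$. It is $C$--invariant.

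Suppose $Y\cap gY$ has positive measure, with $g\notin C$. Then there are
sequences of distinct elements $c_n\in C$ and $c_m'\in gCg^{-1}$, and a $t$, with
$\lim_n\lim_m\lambda(c_nK_t\cap c_m'K_t)>0$. By (c) the elements $c_n^{-1}c_m'$,
for $m\gg n\gg1$, lie in finitely many left cosets of centralisers. For each
large $n$ one of these cosets contains infinitely many of them, and so equals
$c_n^{-1}gCg^{-1}$. By malnormality these cosets are all different, a
contradiction. So the translates of $Y$ form an induced ideal system, against
Proposition \ref{induced}.

\begin{claim}\label{recurrent}
Almost every wall in a measurable set $\cA$ lies in $g\cA$ for infinitely many
$g$. No set of walls of positive measure defines a single subset of $\partial$.
\end{claim}

If the first statement fails, the translates of some set $\cA$ of positive
measure have bounded overlap. Then $\sum_x\lambda(\cA\cap xK_{t_0})<\infty$, so
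some $\hat A$ has finite coboundary. Both its sides are infinite, contradicting
(D1). The second statement follows from the first and Claim \ref{mixing}.

\smallskip
By Lemma \ref{pieces} there are $\theta\in(0,t_0)$ and sets $\cA,\cB$ of finite
positive measure such that each side of each $A\in\cA$ meets each side of each
$B\in\cB$ in $\nu$--measure at least $\theta$. Put $\eps=\theta/100$. Shrinking
these sets, we may assume that each has diameter at most $\eps$ for the metric
$\nu(A\triangle A')$. Call a wall \emph{pure at} $x$ if its $\nu_x$--measure is
within $\eps$ of $0$ or $1$. Such a wall does not separate $x$ from a neighbour.

\begin{claim}\label{slab}
Let $D_i$ be a side of a wall in $g_i\cB$, for $i=1,2$, with
$\nu_{g_2}(D_1)\le\eps$ and $\nu_{g_1}(D_2)\le\eps$. If
$A,A'\in g_1\cA\cap g_2\cA$, then $D_1$ and $D_2$ are disjoint and
$A\triangle A'\subset D_1\cup D_2$.
\end{claim}

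Measuring with $\nu_{g_1}$ and $\nu_{g_2}$ shows that each of $D_1-D_2$,
$D_2-D_1$ and $(D_1\cup D_2)^c$ meets both $A\cap A'$ and $(A\cup A')^c$. Apply
(a) to $A,D_1,D_2$ and to $A^c,D_1,D_2$ to see that $D_1\cap D_2$ is null. Then
apply (b) to $A,A',D_1,D_2^c$.

\smallskip
By Claim \ref{recurrent} there are $g_1,\dots,g_6$, as far apart as we please,
such that $\bigcap g_i\cA$ has positive measure. By Claim \ref{mixing} there are
then a set $\cB'\subset\cB$ of positive measure and numbers
$\tau_{ij}\in\{0,1\}$ with $|\nu_{g_j}(g_iB)-\tau_{ij}|\le\eps$ for all
$B\in\cB'$ and $i\ne j$.

If $\tau$ were symmetric it would be constant on some three indices. Claim
\ref{slab} would then give three disjoint sets such that the union of any two
contains $A\triangle A'$, for all $A,A'\in\bigcap g_i\cA$. So $A=A'$, against
Claim \ref{recurrent}. Hence $\tau_{ij}=1$ and $\tau_{ji}=0$ for some $i,j$. Put
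$g=g_i^{-1}g_j$ and $\cA'=\cA\cap g\cA$. Then $\cA'$ has positive measure, and
for $B\in\cB'$ we have $\nu_g(B)\ge1-\eps$ and $\nu(gB)\le\eps$. By Claim
\ref{slab}, for all $A,A'\in\cA'$ and $B,B'\in\cB'$,
\begin{equation}\label{between}
gB'\subsetneq B,\qquad (A\triangle A')\cap(B-gB')=\emptyset .
\end{equation}

Let $p(x)$ be the proportion of $A\in\cA'$ with $x\in\hat A$, and $q(x)$ the
proportion of $B\in\cB'$ with $x\in\hat B$. By \eqref{between},
$q(g^{-1}x)>0$ implies $q(x)=1$. So $H=\{q>1/2\}$ contains $gH$. Define the
\emph{level} $n(x)$ to be the largest $n$ with $x\in g^nH$.

Levels are finite. We have $1\in g^{-1}H-gH$. If $y\notin g^nH$ and
$x\in g^{n+k}H$, then the walls of the disjoint families $g^j\cB'$, $n<j<n+k$,
all separate $x$ from $y$, and this bounds $k$. So we have a $g$--invariant set
$$Z=\{x:p(g^{-n(x)}x)>1/2\}.$$

We show that $\delta Z$ is finite modulo $\langle g\rangle$. Consider an edge
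joining a point $y$ of level $0$ to a point $x$ of level at least $0$. By Claim
\ref{mixing}, after excluding finitely many $x$ we may assume that $99\%$ of the
walls in each of $\cA'$, $g\cA'$, $\cB'$, $g\cB'$, $g^2\cB'$ are pure at $x$.

\hd{Case 1}$n(x)=0$. There are $B,B'\in\cB'$ with $\nu_x(B-gB')\ge1-2\eps$. If
the edge were in $\delta Z$, there would also be $A,A'\in\cA'$ with
$\nu_x(A-A')\ge1-2\eps$. This contradicts \eqref{between}.

\hd{Case 2}$n(x)=1$. There are $B,B'\in\cB'$ with $\nu_x(gB-gB')\ge1-2\eps$. By
(b), any two walls of $g\cA$ agree on $gB-gB'$. So all walls of $\cA'\cup g\cA'$
that are pure at $x$ put $x$ and $y$ on one and the same side. Hence $p(y)$ and
$p(g^{-1}x)$ are both near $0$ or both near $1$, and the edge is not in
$\delta Z$.

\hd{Case 3}$n(x)\ge2$. Then more than half the walls of $g^2\cB'$ separate $x$
from $y$, so this case does not occur.

\medskip
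Finally, fix $A_0\in\cA'$ and $B_0\in\cB'$, so that
$\nu_g(A_0-gB_0)\ge\theta$. By Markov's inequality a non-null set of points of
$A_0-gB_0$ lie in three quarters of the walls of $\cA'$, in three quarters of
those of $\cB'$, and outside three quarters of those of $g\cB'$. A walk ending
at such a point eventually stays in $Z$ at level $0$. So $Z$ has infinitely many
points of level $0$. Using $A_0^c$ in place of $A_0$, so does $Z^c$. Points of
level $0$ lie in different $\langle g\rangle$--orbits, so $Z$ contradicts (D3).
\end{proof}

\section{Bibliographical Remarks}

Neumann and Swarup \cite{NS} obtained the JSJ--decomposition of a 3--manifold by
asking which annuli and tori cross, with an eye to a theory for groups. The
cross-connected components and pretrees used in Lemmas \ref{connected} and
\ref{pieces} come from that theory, as developed by Dunwoody and Swenson
\cite{DS} and Scott and Swarup \cite{SS}. Wall \cite{Wa} surveys its consequences
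for $PD_3$--groups.

The closest earlier results need extra hypotheses. Kropholler and Roller
\cite{KR} give criteria for a $PD_n$--group to split over a subgroup
commensurable with a given $PD_{n-1}$--subgroup. Kapovich and Kleiner \cite{KK2}
show that a $PD_3$--group acting geometrically on a CAT(0) space is hyperbolic
or contains $\Z^2$. Markovic \cite{Mar} recognises Kleinian groups from a rich
supply of quasiconvex surface subgroups, but starts from a hyperbolic group. Hass
and Scott \cite{HS} recover a 3--manifold from an immersed surface under
conditions on how its lifts intersect. For other partial answers to Wall's
question see \cite{BB,HT}.

Several tools are borrowed. Measured limits of large fillings go back to Mosher
and Oertel \cite{MO}. Kielak and Kropholler \cite{KiK} and Kielak and Nowak
\cite{KN} use duality to turn isoperimetry into statements about cochains. The
area bound for convex hulls in Claim \ref{two} is used in the manner of
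Benjamini and Eldan \cite{BE}, and \eqref{poincare} is the argument of Coulhon
and Saloff-Coste \cite{CS}. The inequality in Lemma \ref{three} is familiar from
the study of nearly minimal cuts in graphs \cite{Bz}, and property (a) is the
weak compatibility of Bandelt and Dress \cite{BD}. Lemma \ref{commute} is
modelled on Zassenhaus's lemma. That small separating sets should force
splittings is the theme of Papasoglu \cite{Pap} and of Bensaid, Genevois and
Tessera \cite{BGT}.

\end{document}
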